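# Chern classes, single integrals, and configurations of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Chern class $c_n$ is given by a universal local formula in Goncharov's exponential Deligne complex. Such formulas were known for $n\le 4$. The only special functions that occur in ours are logarithms of algebraic functions and the integrals
$$\int \log f_1\cdots\log f_{m-1}\,d\log f_m,\qquad m\le n.$$
The formula comes from a cocycle with values in a complex
$$\mathcal P_n\to\mathcal P_{n-1}\otimes F^*\to\dots\to\mathcal P_2\otimes\Lambda^{n-2}F^*\to\Lambda^nF^* .$$
The same method shows that the complex of generic configurations of $m$ points in $\mathbb{CP}^{n-1}$ is rationally acyclic for $m<2n$. This bound is sharp.

## 1. Introduction and main results

All fields have characteristic zero, and all abelian groups are tensored with $\mathbb Q$.

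### 1.1. A motivation: local formulas for all Chern classes

**1. The problem.** A Čech cocycle for $c_1$ is obtained from logarithms of transition functions. For $c_2$ one also needs the dilogarithm, which is a primitive of $-\log(1-f)\,d\log f$. Goncharov [G15] asked for similar formulas for all Chern classes.

To handle multivalued functions he introduced the exponential resolution of $\mathbb Q(n)$,
$$\mathbb Q^\bullet_{\mathbf E}(n):\quad \mathcal O(n-1)\to\mathcal O^*\otimes\mathcal O(n-2)\to\dots\to\otimes^{n-1}\mathcal O^*\otimes\mathcal O\to\otimes^n\mathcal O^*,$$
and the complex
$$\Gamma_{\mathcal D}(n)=\mathrm{Cone}\bigl(\mathbb Q^\bullet_{\mathbf E}(n)\oplus F^n\Omega^\bullet\to\Omega^\bullet\bigr)[-1],$$
which computes rational Deligne cohomology. He obtained cocycles for $c_n$ in this complex for $n\le4$, and left $n>4$ open.

**2. The answer.** One expects $c_n$ to require polylogarithms of weight $n$, and in general these are $n$-fold iterated integrals. It turns out that one integration of a product of logarithms is enough. A *single integral of weight $m$* is a primitive of a form $\log f_1\cdots\log f_{m-1}\,d\log f_m$.

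Put $G=GL_N$. The varieties $G^p$ form the classifying space $BG$. Any $p+1$ frames of an $N$-dimensional space give a point of $G^p$.

**Theorem 1.1.** *Let $1\le n\le N$. There are dense Zariski open sets $B_p\subset G^p$, stable under the face maps, and finitely many algebraic functions $f$ on them, with the following properties. The functions $f$ are obtained from matrix entries and algebraic numbers by arithmetic operations and square roots.*

*a) The universal Chern class $c_n^{\mathcal D}$ is represented on $B_\bullet$ by a cocycle*
$$C_p\in\Gamma\bigl(B_p(\mathbb C),\Gamma_{\mathcal D}^{2n-p}(n)\bigr),\qquad n\le p\le 2n-1 .$$
*Its only differential form component is a combination of forms $d\log f_1\wedge\dots\wedge d\log f_n$. Its other components are locally finite sums of tensors with entries $\varphi$ or $\exp\varphi$. Each $\varphi$ is a polynomial over $\mathbb Q[(2\pi i)^{\pm1}]$ in the $\log f$ and in their single integrals of weight $\le n$, and has degree at most one in the integrals.*

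*b) Every complex vector bundle $E$ of rank $N$ on a compact manifold has local frames whose transition functions take values in $B_\bullet$. Substituting them in the $C_p$ gives a Čech cocycle for $c_n(E)$. For a holomorphic bundle it gives a cocycle for the Chern class in rational Deligne cohomology.*

### 1.2. Motivic complexes of classical shape

Let $\mathcal G(F)=\bigoplus_{n\ge1}\mathcal G_n(F)$ be the Goncharov Lie coalgebra of Kupers, Rudenko and Sierra [KRS1]. It is spanned by multiple polylogarithms, and $\mathcal G_1=F^*$. Let $\bar\delta$ be the cobracket of the quotient $\bar{\mathcal G}=\mathcal G/\mathcal G_1$. Set
$$\mathcal P_m(F)=\mathrm{Ker}\bigl(\bar\delta:\mathcal G_m\to\Lambda^2\bar{\mathcal G}\bigr),\qquad m\ge2 .$$
Since $\delta^2=0$, the weight $n$ part $CE^\bullet(F;n)$ of the cochain complex $\Lambda^\bullet\mathcal G$ has a subcomplex
$$\mathcal P^\bullet(F;n):\quad\mathcal P_n\to\mathcal P_{n-1}\otimes F^*\to\dots\to\mathcal P_2\otimes\Lambda^{n-2}F^*\to\Lambda^nF^*,$$
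placed in degrees $[1,n]$. For $n\le3$ this is the classical polylogarithmic complex, by [KRS1, Theorem C.c].

**Theorem 1.2.** *Let $F$ be quadratically closed. Then $H^i(\bar{\mathcal G}(F))=0$ for $i\ge2$. Consequently $\mathcal P^\bullet(F;n)\hookrightarrow CE^\bullet(F;n)$ is a quasi-isomorphism.*

The vanishing is the form that Goncharov's freeness conjecture [G95] takes for $\mathcal G$, apart from the description of the generators. In Section 4 we use it to construct universal Chern cocycles with values in $\mathcal P^\bullet(F;n)$.

### 1.3. Configurations of points

Points of $\mathbb P^{n-1}(F)$ are *in general position* if any $n$ or fewer of them are independent. For $m>n$, let $PC_m(n)$ be the $\mathbb Q$-space generated by the $PGL_n(F)$-orbits of $m$-tuples in general position, taken skew-symmetric in the points. The alternating sum of the maps forgetting a point makes $PC_\bullet(n)$ a complex.

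**Theorem 1.3.** *Let $F$ be quadratically closed and $n\ge2$. Then $H_m(PC_\bullet(n))=0$ for $m<2n$. The group $H_{2n}(PC_\bullet(n))$ surjects onto $\mathcal P_n(F)\neq0$.*

So homology first appears at $2n$ points, which is the number of arguments of the Grassmannian $n$-logarithm. For $n=2$ the group $H_4$ is given by cross-ratios modulo the five term relation.

### 1.4. Earlier work and open questions

**1. Cocycles.** The cases $n\le4$ rest on [G93], [G95], [G15] and [GR]. Grassmannian polylogarithms were constructed by Hanamura and MacPherson [HM] and by Hain [H]. Brylinski and McLaughlin [BM] gave Čech cocycles which depend on choices of singular chains in $G$. Kupers, Rudenko and Sierra [KRS2] expressed the Borel classes by multiple polylogarithms, and proved that $\mathcal G(F)$ is cofree for number fields.

**2. Methods.** We rely on the structure theory of [GKRW] and [KRS1]. The use of square roots and a Vandermonde determinant to separate weights comes from [CGRR], where the surjectivity part of the depth conjecture is proved. Polylogarithms with an initial block of zeros were used by Rudenko [R]. Our specialisation map is modelled on that of [CMRR].

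**3. What is not proved.** The group $\mathcal P_m$ contains the classical $m$-logarithms. We do not prove that they span it; this is the depth one case of Goncharov's depth conjecture. Our cocycles are finite and universal, but they are constructed recursively, and we have no closed expression for their coefficients. We do not know whether the square roots can be avoided.

**Organisation of the paper.** Section 2 establishes identities in $\mathcal G$. Section 3 proves Theorem 1.2. In Section 4 we construct the motivic Chern cocycles and prove Theorem 1.3. In Section 5 we pass to periods and prove Theorem 1.1.

## 2. Identities for correlators

### 2.1. The Goncharov Lie coalgebra

Block sum makes $\mathbf R(F)=\bigoplus_{n\ge0}C_*(GL_n(F);\mathbb Q)$ an $E_\infty$-algebra, graded by the rank $n$. Write $H^{E_\infty}_{n,d}$ for the homology of its derived indecomposables. We use the following results; see [GKRW] and [KRS1, §1.2, Theorems C.a–C.c].

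**(K1)** $H^{E_\infty}_{n,d}=0$ for $n\ge2$ and $d<2n-1$. By definition $\mathcal G_n=H^{E_\infty}_{n,2n-1}$. The cobracket is induced by the quadratic part of the differential in a quasi-free commutative model of $\mathbf R$.

**(K2)** $\mathcal G_n$ is generated by correlators $\mathrm{Cor}(x)$ of non-constant tuples $x=(x_0,\dots,x_n)\in F^{n+1}$. The defining relations are translation invariance, cyclic symmetry, the shuffle relations in $x_1,\dots,x_n$, and
$$\mathrm{Cor}(x)-\mathrm{Cor}(y)=\sum\pm\,\mathrm{Cor}\Bigl(0,\frac{x_{i_1}-x_{j_1}}{y_{i_1}-y_{j_1}},\dots,\frac{x_{i_n}-x_{j_n}}{y_{i_n}-y_{j_n}}\Bigr).\tag{1}$$
The sum runs over a fixed finite signed set of sequences of pairs, each forming a spanning tree on $\{0,\dots,n\}$. Terms with a zero denominator are omitted. In weight one, $\mathrm{Cor}(x_0,x_1)=x_1-x_0\in F^*$.

**(K3)** For distinct $x_i$, with indices taken modulo $n+1$,
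$$\delta\,\mathrm{Cor}(x)=\sum_{j=0}^n\sum_{i=1}^{n-1}\mathrm{Cor}(x_j,\dots,x_{j+i})\wedge\mathrm{Cor}(x_j,x_{j+i+1},\dots,x_{j+n}).\tag{2}$$

**(K4)** There is a Hodge realisation [KRS1]. It is a Lie coalgebra map from $\mathcal G(\mathbb C)$ to the Lie coalgebra of framed Hodge–Tate structures, and it takes correlators to Hodge correlators.

We put $\mathrm{Cor}(a,\dots,a)=0$. For $n\ge2$ the shuffle relations give $\mathrm{Cor}(0,a,\dots,a)=0$. Then (1) gives $\mathrm{Cor}(\lambda x)=\mathrm{Cor}(x)$ for $\lambda\in F^*$.

We picture a term of (2) as a cut of a polygon, running from the vertex $x_j$ to an edge.

**Symbols.** Let $\mathrm{CoLie}(A)$ be the cofree conilpotent Lie coalgebra on $A$. It consists of words $[a_1|\dots|a_n]$ modulo shuffles, with the deconcatenation cobracket. This cobracket is injective in lengths $\ge2$. For a field extension $E/F$, the *symbol* is the graded Lie coalgebra map
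$$s:\mathcal G(E)\to\mathrm{CoLie}(E^*/F^*)$$
extending the projection in weight one. It kills the image of $\mathcal G(F)$.

### 2.2. Rigidity and specialisation

Let $W$ be an $F$-space of dimension $n\ge2$. View its elements as functions on $W^*$. An affine basis $u=(u_0,\dots,u_n)$ of $W$ then has a symbol $s(u)=s(\mathrm{Cor}(u))$, whose letters are lines in $W$. For nonzero $x\in W^*$ put
$$\mathrm{ev}_x(u)=\mathrm{Cor}(x(u_0),\dots,x(u_n)).$$

**Lemma 2.1.** *If $\rho$ is a linear combination of affine bases and $s(\rho)=0$, then $\mathrm{ev}_x\rho$ is independent of $x\ne0$. Modulo the shuffle relations, every relation (1) has the form $\mathrm{ev}_x\rho=\mathrm{ev}_y\rho$ for such a $\rho$.*

*Proof.* Fix $y\ne0$. In the notation of (1), write $v_r=u_{i_r}-u_{j_r}$ and set
$$\rho_y(u)=u-\sum\pm\bigl(0,v_1/y(v_1),\dots,v_n/y(v_n)\bigr).$$
Take the symbol of (1), written over $F(W^*)$ for the tuples $u$ and $y(u)$. We get $s(\rho_y(u))=0$. Relation (1) reads $\mathrm{ev}_x\rho_y(u)=\mathrm{ev}_y\rho_y(u)$. This proves the second claim.

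Let $\pi_y$ delete the words having a letter in $\mathrm{Ker}\,y$. If all $y(w_r)=1$, then (2) gives by induction $\pi_ys(0,w_1,\dots,w_n)=[w_1|\dots|w_n]$. Hence $\pi_ys(u)=\sum\pm[v_1|\dots|v_n]$. So $\mathrm{ev}_x(u)-\mathrm{ev}_y(u)$ is the image of $\pi_ys(u)$ under the linear map
$$[v_1|\dots|v_n]\mapsto\mathrm{Cor}\bigl(0,x(v_1)/y(v_1),\dots,x(v_n)/y(v_n)\bigr).$$
This proves the first claim. ∎

Consider the valuation of $F(t)$ at $t=0$. To specialise a non-constant tuple, translate it and multiply by a power of $t$ so that its entries are integral and not all congruent. Then put $t=0$.

**Lemma 2.2.** *This rule defines a linear map $\mathrm{sp}:\mathcal G(F(t))\to\mathcal G(F)$. Formula (2) holds for all tuples.*

*Proof.* Weight one is clear, and so are the first three kinds of relations. Let $W$ be an $F(t)$-space of dimension $n\ge2$, and let $s(\rho)=0$. By Lemma 2.1 we must show that the specialisation of $\mathrm{ev}_x\rho$ is independent of $x$.

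Fix a lattice $\Lambda\subset W$, and let $u$ be an affinely independent tuple. Define $\bar s(u)$ by reducing the letters of $s(u)$ to lines in $\Lambda/t\Lambda$, and deleting the words whose reduced letters are dependent. Normalise $u$ so that its points lie in $\Lambda$ and are not all congruent. Call $u$ *regular* if the reductions $\bar u_i$ are affinely independent. In that case $\bar s(u)=s(\bar u)$.

We claim that otherwise $\bar s(u)=0$. Pairs are regular. By induction, only cuts into two regular tuples contribute to $\delta\bar s(u)$. There are two cases.

- Neither tuple lies in one congruence class. Then all reduced letters have the form $\bar u_i-\bar u_j$. They are dependent, since $u$ is not regular, so the term is deleted.
- One tuple lies in a congruence class. Then the other has distinct reductions, so the first is the whole class. It is cut off twice, once at each of its ends. The two terms are equal and have opposite signs.

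Thus $\delta\bar s(u)=0$, which proves the claim.

An affine basis is regular exactly when its differences span a lattice homothetic to $\Lambda$. Group the terms of $\rho$ by this homothety class. By the claim, the reduction $\bar\rho_\Lambda$ of each group has zero symbol. The specialisation of $\mathrm{ev}_x\rho$ is $\sum_\Lambda\mathrm{ev}_{\bar x}\bar\rho_\Lambda$, where $\bar x\neq0$ is the normalised reduction of $x$ on $\Lambda$. By Lemma 2.1 it is independent of $x$. So $\mathrm{sp}$ is well defined.

Now denote the right side of (2) by $\delta'$. It commutes with specialisation of tuples [CMRR, §2.2]; this is the same cancellation in pairs. Write a given correlator over $F$ as $\mathrm{ev}_x(u)=\mathrm{ev}_x\rho$, where $\rho=\rho_x(u)$. Choose $y$ separating the points of every tuple of $\rho$, and put $h=x+t(y-x)$. By Lemma 2.1 and (K3),
$$\delta\,\mathrm{ev}_x\rho=\delta\,\mathrm{ev}_h\rho=\delta'\mathrm{ev}_h\rho .$$
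Apply $\mathrm{sp}$, and note that $\delta'(0,1,\dots,1)=0$. We get $\delta\,\mathrm{ev}_x(u)=\delta'\mathrm{ev}_x(u)$. ∎

### 2.3. Pencils and duplication

**Lemma 2.3.** *Let $\xi\in\mathcal G_n(F(t))$ be a combination of correlators $\mathrm{Cor}(a+tb)$ with $a,b\in F^{n+1}$. If its symbol over $F$ vanishes, then $\xi=\mathrm{sp}\,\xi\in\mathcal G_n(F)$.*

*Proof.* If $b$ is a constant tuple, the correlator lies in $\mathcal G_n(F)$. Otherwise (1) with $y=b$ gives
$$\mathrm{Cor}(a+tb)=\mathrm{Cor}(b)+\sum\pm\,\mathrm{Cor}(-t,r_1,\dots,r_n),\qquad r_i\in F .$$
By (2), the symbol of $\mathrm{Cor}(-t,r_1,\dots,r_n)$ is $[t+r_1|\dots|t+r_n]$. So a combination of these correlators with zero symbol is a combination of shuffle relations. ∎

**Lemma 2.4.** *Let $n\ge2$, and let $y$ have both a zero entry and a nonzero entry. Then*
$$\mathrm{Cor}(y_0^2,\dots,y_n^2)=\sum_{\epsilon_i=\pm1,\ \epsilon_0=1}\mathrm{Cor}(\epsilon_0y_0,\dots,\epsilon_ny_n).\tag{3}$$

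*Proof.* First let $y$ be any tuple with distinct entries. By (1),
$$\mathrm{Cor}(y^2)-\mathrm{Cor}(y)=\sum\pm\,\mathrm{Cor}(0,y_{i_1}+y_{j_1},\dots,y_{i_n}+y_{j_n}).$$
For non-constant $\epsilon$, apply (1) to $\mathrm{Cor}(\epsilon y)-\mathrm{Cor}(\epsilon)$. Only trees whose edges all join opposite signs survive, and the ratios are $(y_i+y_j)/2$. A spanning tree has exactly one such colouring with $\epsilon_0=1$. So (3) holds up to the constant $\sum_\epsilon\mathrm{Cor}(\epsilon)$.

By specialisation, the same is true for the tuples $y$ in the statement. Taking $y=(1,0,\dots,0)$ shows that the constant is zero. ∎

## 3. Proof of Theorem 1.2

**An example.** Formula (2) gives
$$\bar\delta\,\mathrm{Cor}(0,0,1,x,xy)=-\mathrm{Cor}(0,1,x)\wedge\mathrm{Cor}(0,1,y).$$
So $\bar\delta$ acts here as deconcatenation of the word $(x,y)$. We construct a filtration for which this holds in general.

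A *letter* is a pair $(x,a)\in F^*\times\mathbb Z_{\ge0}$, and its *cost* is $2+a$. The cost $|w|$ of a word $w=(x_1,a_1)\cdots(x_d,a_d)$ is the sum of the costs of its letters. Put $p_i=x_1\cdots x_i$ and $p_0=1$. For $k\ge1$ define
$$L_k(w)=\mathrm{Cor}(0^k,p_0,0^{a_1},p_1,\dots,0^{a_d},p_d)\in\bar{\mathcal G},$$
where $0^a$ denotes $a$ zeros. This is zero for the empty word. Let $D_c$ be the span of all $L_k(w)$ with $|w|\le c$.

**Step 1. The cobracket.** For a tuple $T$ with $\nu$ nonzero entries and $z$ zeros, put $r(T)=2(\nu-1)+z$. If $T$ contains $k\ge0$ cyclically consecutive zeros, then in $\bar{\mathcal G}$
$$\mathrm{Cor}(T)\in D_{r(T)-\max(k,1)}.\tag{4}$$
Indeed, the correlator vanishes if $\nu\le1$. If $T$ has a zero, rotate a longest block of zeros to the front and rescale. If it has none, first translate one entry to zero, which lowers $r$. In particular $D$ is finite and exhaustive in each weight.

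Let $T$ be the tuple defining $L_k(w)$, so that $|w|=r(T)-k$. Consider a cut into $T'$ and $T''$. Then $r(T')+r(T'')$ equals $r(T)$ if the vertex of the cut is nonzero, and equals $r(T)-1$ otherwise.

We may assume that neither tuple consists of zeros only. The initial block then leaves blocks of $k'$ and $k''$ zeros in them, with $k'+k''\ge k$. By (4), the term has total filtration less than $|w|$, unless the vertex is some $p_i$ and the edge lies strictly inside the initial block. Hence, modulo lower filtration,
$$\bar\delta L_k(w)\equiv-\sum_{w=w'w''}\ \sum_{\substack{k'+k''=k\\ k',k''\ge1}}L_{k'}(w')\wedge L_{k''}(w'').\tag{5}$$
So $\mathfrak g=\mathrm{gr}^D\bar{\mathcal G}$ is a Lie coalgebra, bigraded by weight $n$ and cost $c$.

**Step 2. Shuffles.** We claim that for non-empty words $u,v$,
$$\sum_{w\ \text{a shuffle of}\ u,v}L_k(w)\in D_{|u|+|v|-1}.\tag{6}$$
First let the $x_i$ be independent variables. Write $w^-$ for $w$ without its last letter, and set
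$$\mathrm{Li}_k(w)=(-1)^d\bigl(L_k(w)-L_{k+a_d+1}(w^-)\bigr).$$
This is the correlator expression for the iterated integral $(-1)^dI(0;0^k,p_0,0^{a_1},\dots,p_{d-1},0^{a_d};p_d)$; see [CMRR, §1.2]. Modulo products, that integral is the coefficient of $z^k$ in
$$\sum_{0<m_1<\dots<m_d}\ \prod_{i=1}^d\frac{x_i^{m_i}}{(m_i+z)^{a_i+1}} .$$

The product of the series for $u$ and $v$ is the sum of the series for their quasi-shuffles. These are the shuffles, together with words in which some pairs of letters are merged:
$$(x,a),(x',a')\mapsto(xx',a+a'+1).$$
These identities hold for Hodge multiple polylogarithms [G01], [G02], and hence for symbols. So the sum $\xi$ of the $\mathrm{Li}_k(w)$ over all quasi-shuffles has zero symbol.

Let $t$ be one of the variables. Lemma 2.3 gives $\xi=\mathrm{sp}\,\xi$. At $t=0$ a final segment of the $p_i$ vanishes and joins the initial block, so $\mathrm{sp}\,\xi\in D_{|u|+|v|-1}$. Merging two letters lowers the cost by one, and passing to $w^-$ also lowers it. This proves (6).

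We have obtained an identity between correlators whose nonzero entries are monomials in the variables. By Lemma 2.2 it persists for arbitrary values of the variables in $F^*$.

**Step 3. Separation of weights.** Let $A$ be the vector space with the letters as a basis, and let $\mathfrak c=\mathrm{CoLie}(A)$, graded by cost. Define $\phi_n(w)\in\mathfrak g_{n,|w|}$ to be the class of $-L_k(w)$, where $k$ is chosen to make the weight $n$. Put $\phi_n(w)=0$ if there is no such $k\ge1$. By (5) and (6), the maps $\phi_n$ are defined on $\mathfrak c$, and
$$\delta\phi_n=\sum_{n'+n''=n}(\phi_{n'}\wedge\phi_{n''})\,\delta .$$

Fix $K\geq1$. The components of $\mathfrak g$ with $n>Kc$ form a coideal. The quotient $\mathfrak g^{K}$ agrees with $\mathfrak g$ in weights $\le K$, and has finitely many weights in each cost. So $\phi=\sum_n\phi_n$ is a map $\mathfrak c\to\mathfrak g^K$ of Lie coalgebras graded by cost.

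We show that $\phi$ is surjective. Since $F$ is quadratically closed, we can define an operator on letters,
$$\Psi(x,a)=\tfrac12\bigl((\sqrt x,a)+(-\sqrt x,a)\bigr),$$
and extend it multiplicatively to words. Formula (3) says that $\phi_n\Psi=2^{-n}\phi_n$. Hence
$$\phi(\Psi^jw)=\sum_{n\le K|w|}2^{-nj}\phi_n(w),\qquad j\ge0 .$$
The Vandermonde determinant is nonzero, so each $\phi_n(w)$ lies in the image. These elements span $\mathfrak g^K$.

**Step 4. Conclusion.** We use the dual of the Shirshov–Witt theorem on subalgebras of free Lie algebras, and recall its proof. The map $\phi$ induces a surjection from the shuffle algebra $T$ on $A$ onto the coenveloping Hopf algebra $U^c(\mathfrak g^K)$. By Milnor and Moore [MM, §4], a connected graded Hopf algebra is a cofree comodule over each of its quotient Hopf algebras. So
$$0\to\mathbb Q\to T\to A\otimes T\to0$$
is an injective resolution over $U^c(\mathfrak g^K)$. Thus $H^i(\mathfrak g^K)=0$ for $i\ge2$.

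Since $K$ is arbitrary, the same holds for $\mathfrak g$. Since $D$ is finite in each weight, it holds for $\bar{\mathcal G}$.

Finally, filter $CE^\bullet$ by the number of factors of weight one. The associated graded complex is $\Lambda^\bullet\bar{\mathcal G}\otimes\Lambda^\bullet F^*$. Its cohomology is $(\mathbb Q\oplus\bigoplus_m\mathcal P_m)\otimes\Lambda^\bullet F^*$, which is the associated graded of $\mathcal P^\bullet$. Theorem 1.2 is proved. ∎

By (5), the classical polylogarithms $\mathrm{Cor}(0^{n-1},1,x)$ lie in $\mathcal P_n$. Their iterated cobracket is $\pm((1-x)\wedge x)\otimes x^{\otimes(n-2)}$, which is nonzero for $x=3$. So $\mathcal P_n\ne0$.

## 4. Homology of general linear groups

### 4.1. The total Chern class

We represent $\mathbf R$ by a commutative DG algebra which is functorial in $F$. Take for $\mathbf R_n$ the normalised chains of $GL_n(F)$, modulo conjugation by permutation matrices, with the shuffle product. This algebra models $\coprod B(GL_n\rtimes S_n)$, whose monoidal projection to $\coprod BGL_n$ is a rational equivalence. Let $\sigma$ be the generator of $\mathbf R_1$ in degree zero.

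We construct a functorial quasi-free model $M=S(\bigoplus_nQ_n)\to\mathbf R$ by induction on the rank. Put $Q_1=\mathbf R_1$. Given the subalgebra $M'$ generated in ranks $<n$, the complex $\mathrm{Cone}(M'_n\to\mathbf R_n)$ has homology $H^{E_\infty}_{n,*}$. By (K1) it is enough to adjoin
$$Q_n=\tau_{\ge2n-1}\mathrm{Cone}(M'_n\to\mathbf R_n).$$

Place $CE^i(F;n)$ in homological degree $2n-i$. Define an algebra map $c:M\to\Lambda^\bullet\mathcal G$ as follows. It sends $\sigma$ to $1$. On $Q_{n,2n-1}$ it is the projection onto $H_{2n-1}(Q_n)=\mathcal G_n$. It kills the other generators. With $\sigma\mapsto0$ instead, one gets the Koszul truncation of [KRS2].

**Lemma 4.1.** *The map $c$ commutes with the differentials.*

*Proof.* Let $q\ne\sigma$ be a generator of rank $n$, so that $dq$ has degree $\ge2n-2$. A monomial surviving under $c$ is a product of $\sigma^a$ and $i$ generators from the spaces $Q_{m,2m-1}$. In rank $n$ its degree is $2n-2a-i$. So $2a+i\le2$, and there are three cases.

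- If $(a,i)=(0,2)$, we get the quadratic part of $dq$, which is the cobracket of $c(q)$.
- If $(a,i)=(0,1)$, we get a boundary in $Q_n$, which is killed by $c$.
- If $(a,i)=(1,0)$, then $q$ is a $1$-chain of $F^*$, and $dq=0$. ∎

Let $c_n:M_N\to CE(F;n)$ be the weight $n$ component of $c$. We compute it on the diagonal torus. On $H_*(GL_1(F))=\Lambda^\bullet F^*$ the map $c$ is the projection onto $\mathbb Q\oplus F^*$. Let $z_0$ be the Pontryagin product of $n$ matrices $\mathrm{diag}(a_{j1},\dots,a_{jN})$, $1\le j\le n$. Multiplicativity gives
$$c_n[z_0]=\Bigl[\sum_{i_1,\dots,i_n\ \text{distinct}}a_{1i_1}\wedge\dots\wedge a_{ni_n}\Bigr].\tag{7}$$

### 4.2. Universal cocycles

Let $k=\overline{\mathbb Q}\subset\mathbb C$ and $K_p=k(G^p)$. Let $\widetilde K_p$ be the quadratic closure of $K_p$. For a quadratically closed field $F\supset k$, the simplices $[g_1|\dots|g_p]$ with algebraically independent entries span a subcomplex $C^{\rm gen}_*(F)\subset C_*(G(F))$.

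If $F$ has infinite transcendence degree, this subcomplex computes $H_*(G(F))$. Indeed, the corresponding homogeneous complex is free over $G(F)$, and any cycle in it can be coned off by a generic element.

Let $\mathcal F$ be a functor from fields to $\mathbb Q$-spaces commuting with filtered colimits. Natural maps $C_p^{\rm gen}\to\mathcal F$ on quadratically closed fields correspond to elements of $\mathcal F(\widetilde K_p)^{\mathrm{Gal}(\widetilde K_p/K_p)}$. This is an exact functor of $\mathcal F$. So a natural chain map from $C^{\rm gen}_*$ lifts, up to homotopy, through any natural quasi-isomorphism of complexes of such functors.

Lift $C^{\rm gen}_*\to\mathbf R_N$ to $M_N$, apply $c_n$, and lift again using Theorem 1.2. We obtain the following.

**Proposition 4.2.** *There is a natural chain map $C_p^{\rm gen}(F)\to\mathcal P^{2n-p}(F;n)$ inducing $c_n$ on homology. It is given by Galois invariant elements of $\mathcal P^{2n-p}(\widetilde K_p;n)$, for $n\le p\le2n-1$.*

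### 4.3. Proof of Theorem 1.3

We compute $\bar{\mathbf R}=\mathbf R\otimes^L_{S(\mathbf R_1)}\mathbb Q$ in two ways.

**Step 1. The minimal model.** Take a minimal model of $\mathbf R$ and set the generators of rank one to zero. By (K1) we get a model $\Lambda^\bullet\bar{\mathcal G}\otimes S(Q')$ of $\bar{\mathbf R}$. In the cohomological grading $i=2n-d$, the space $\bar{\mathcal G}$ has degree $1$, and $Q'$ has degrees $\le0$.

For $q\in Q'$ the element $dq$ is decomposable of degree $\le1$. So the ideal $J=(Q')$ is stable under $d$. Filter by the powers of $J$, and then by the total rank of the factors from $Q'$. Both filtrations are finite in each rank. On the associated graded, only the differential of $\Lambda^\bullet\bar{\mathcal G}$ remains.

By Theorem 1.2, both $\bar{\mathbf R}$ and $J$ have no cohomology in degrees $\ge2$. Hence
$$H_d(\bar{\mathbf R}_n)=0\ \text{ for }d<2n-1,\qquad H_{2n-1}(\bar{\mathbf R}_n)\twoheadrightarrow\mathcal P_n.\tag{8}$$

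**Step 2. The Koszul complex.** As in [KRS1, §1.3], consider functors on the groupoid of finite-dimensional $F$-spaces, with the convolution product induced by direct sum. Taking homotopy orbits is symmetric monoidal and preserves colimits. It sends the constant functor to $\mathbf R$, and its part supported on lines to $\mathbf R_1$.

The Koszul resolution therefore gives $H_*(\bar{\mathbf R}_n)=H_*(GL_n(F);Y_\bullet)$. Here $Y_j$ is generated by decompositions
$$F^n=l_1\oplus\dots\oplus l_j\oplus W,$$
skew-symmetric in the lines $l_i$. The differential moves a line into $W$.

Let $X_m$, $m\ge0$, be generated by skew-symmetric $m$-tuples of points in general position in $\mathbb P^{n-1}(F)$. Forgetting $W$ gives a map $Y_\bullet\to X_{\le n}$. On stabilisers it adds the unipotent radical $\mathrm{Hom}(W,\bigoplus l_i)$. The element acting by $2$ on all $l_i$ and trivially on $W$ acts on $H_q$ of this radical by $2^q$. It is central in the Levi factor, so the map is an isomorphism on equivariant homology; compare [NS].

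The complex $X_\bullet$ is acyclic, since $F$ is infinite. So
$$H_d(\bar{\mathbf R}_n)=H_{d+1}(GL_n(F);X_{>n}).$$
For $m>n$ the module $X_m$ is projective over $\mathbb Q[PGL_n(F)]$, with coinvariants $PC_m(n)$. The map $GL_n(F)\to F^*\times PGL_n(F)$, given by the determinant and the projection, has finite kernel. Its cokernel is a torsion group generated by central elements. So it induces an isomorphism on these homology groups, and
$$H_d(\bar{\mathbf R}_n)=\bigoplus_{j\ge0}\Lambda^jF^*\otimes H_{d+1-j}(PC_\bullet(n)).$$
Comparing with (8) proves Theorem 1.3. ∎

## 5. Periods and the proof of Theorem 1.1

Let $\mathcal H$ be the sheaf of Hopf algebras of framed variations of Hodge–Tate structures. We use the period morphism of [G15, §§1.4, 2.3]. It is a natural map of complexes from the weight $n$ cobar complex of $\mathcal H$ to $\Gamma_{\mathcal D}(n)$, with the following components.

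- The $F^n\Omega^\bullet$ component is $f_1\otimes\dots\otimes f_n\mapsto-d\log f_1\wedge\dots\wedge d\log f_n$.
- The $\Omega^\bullet$ component is zero.
- The exponential component of $h_1\otimes\dots\otimes h_i$ is formed from the normalised period matrices $\mathcal M_j$ of the $h_j$. One takes the framed coefficients of $\mathcal M_j\otimes\mathcal M_j^{-1}$, multiplies adjacent tensor factors, and applies $\exp(2\pi i\,\cdot)$ to all factors but the last.

**Step 1. Passing to the cobar complex.** Let $F$ be quadratically closed. Put $H=U^c(\mathcal G(F))$ and $S=\mathrm{Sym}(F^*)\subset H$. Let $\Delta'$ be the reduced coproduct, and set
$$\widetilde{\mathcal P}=\{h\in H_{>0}:\ \Delta'h\in H_{>0}\otimes S_{>0}\}.$$

**Lemma 5.1.** *The spaces $\widetilde{\mathcal P}\otimes S_{>0}^{\otimes(i-1)}$ form a subcomplex of the reduced cobar complex of $H$, and the inclusion is a quasi-isomorphism.*

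*Proof.* Let $I=\mathrm{Spec}\,U^c(\bar{\mathcal G})$. It is a normal subgroup of $\mathrm{Spec}\,H$, with quotient $\mathrm{Spec}\,S$. Up to a shift, the reduced cobar complex computes the cohomology of $\mathrm{Spec}\,H$ with coefficients in $H/\mathbb Q$. We have $\widetilde{\mathcal P}=(H/\mathbb Q)^I$, and the inclusion is the inflation map.

The $I$-module $H$ is injective. So Theorem 1.2 gives $H^j(I,H/\mathbb Q)=H^{j+1}(I,\mathbb Q)=0$ for $j\ge1$. Now apply the Hochschild–Serre spectral sequence. ∎

The projection from the cobar complex of $H$ to $CE^\bullet$ is also a quasi-isomorphism. By Section 4.2, the cocycle of Proposition 4.2 lifts up to homotopy to a cocycle with Galois invariant components
$$h_p\in\bigl(\widetilde{\mathcal P}\otimes S_{>0}^{\otimes(2n-p-1)}\bigr)(\widetilde K_p).$$

**Step 2. The Hodge realisation in families.** Let $K\supset k$ be countable. Consider admissible Hodge–Tate variations on $Y(\mathbb C)$, for smooth affine $k$-varieties $Y$ with $k[Y]\subset K$. Let $\mathcal L(K)$ be the colimit of their Lie coalgebras. Hodge correlators with arguments in $K$ span a Lie subcoalgebra $\mathcal L'(K)$, with $\mathcal L'_1(K)=K^*$; see [G01].

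A $k$-embedding $K\to\mathbb C$ defines a fibre map on $\mathcal L'(K)$. It is injective in weight one. A nonzero element of least weight $m\ge2$ in its kernel would have zero cobracket. It would therefore be an extension of $\mathbb Q(0)$ by $\mathbb Q(m)$, and such extensions are constant by Griffiths transversality. So the fibre map is injective.

Hence (K4) lifts to a Lie coalgebra map $\mathcal G(K)\to\mathcal L'(K)$. It takes correlators to correlators, so it is natural in $K$. It induces a map of Hopf algebras.

The realisations of the $h_p$, their Galois invariance, and the cocycle equations involve finitely many variations. These are defined on finite étale covers of dense open subsets of the $G^p$, $p\le2n$. By invariance, the $h_p$ descend to sections of the sheaves $\mathcal H^{\otimes(2n-p)}$ on these subsets.

Choose a dense affine open $E_{2n}\subset G^{2n+1}$, stable under $G$ and under permutations, all of whose faces lie over these subsets. For $p<2n$ let $E_p$ be its projection to $G^{p+1}$. For $p>2n$ let $E_p$ consist of the tuples all of whose $(2n+1)$-subtuples lie in $E_{2n}$. Put $B_p=E_p/G$. Applying the period morphism to the $h_p$ gives a cocycle $(C_p)$ on $B_\bullet$.

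**Step 3. The periods are single integrals.** A finite-dimensional $S$-comodule is given by commuting nilpotent operators $N_f$. Its normalised period matrix is
$$A=\exp\Bigl(\sum_fN_f\frac{\log f}{2\pi i}\Bigr).$$
So the entries of $A^{\pm1}$ are polynomials in logarithms.

An element $h\in\widetilde{\mathcal P}$ is a matrix coefficient of the subcomodule of $H$ that it generates. That comodule is an extension of an $S$-comodule by $\mathbb Q$. Depending on the convention identifying comodules with variations, its period matrix has one of the forms
$$\mathcal M=\begin{pmatrix}A&0\\ b&1\end{pmatrix},\qquad\mathcal M=\begin{pmatrix}1&0\\ b&A\end{pmatrix}.$$
By Griffiths transversality, the entries of $d\mathcal M\cdot\mathcal M^{-1}$ are rational combinations of forms $d\log f/2\pi i$. So $db=\omega A$ in the first case, and $d(A^{-1}b)=A^{-1}\omega$ in the second, where $\omega$ is a vector of such combinations.

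In both cases, the entries of $\mathcal M^{\pm1}$ have degree at most one in single integrals, with coefficients polynomial in logarithms. Only the first tensor factor of $h_p$ can lie outside $S$. Therefore the $C_p$ have the form stated in Theorem 1.1a).

**Step 4. The cohomology class.** Finitely many points of the sets $E_p$ can all be extended by one generic $g\in G$, and the same $g$ works nearby. So $\mathbb Q[E_\bullet]\to\mathbb Q$ is a resolution by $G$-sheaves on the site of complex manifolds. Hence $B_\bullet$ and $BG$ have the same cohomology with coefficients in any complex of sheaves on this site.

We use the holomorphic form of Bott's theorem [B] for the reductive group $G$. It says that $H^p(BG,\Omega^q)=0$ for $p\ne q$, and
$$H^n(BG,\Omega^n)=\mathbb C[x_1,\dots,x_N]_n^{S_N}.$$
Here $x_i$ is the class of $d\log t_i$ on the diagonal torus. It follows that a class in $H^{2n}(BG,\Gamma_{\mathcal D}(n))$ is determined by its image in $H^n(BG,\Omega^n)$. For our cocycle this image is represented by the $n$-form $\omega=-d\log h_n$. Let $\Phi$ be the corresponding polynomial.

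A class in $H^n(BG,\Omega^n)$ can be evaluated on a holomorphic family of $n$-cycles of $G$ over a small ball, and gives an $n$-form on the ball. Take the cycle $z_0$ of (7), with independent variables $a_{ji}$. Over a larger field it is homologous to a cycle of $C^{\rm gen}_*$. So by (7) the value of $\Phi$ on $z_0$ is
$$-\sum_{i_1,\dots,i_n\ \text{distinct}}d\log a_{1i_1}\wedge\dots\wedge d\log a_{ni_n}.$$

On the other hand, up to a sign depending only on $n$, the value of the monomial $x_{i_1}\cdots x_{i_n}$ on $z_0$ is
$$\sum_{\pi\in S_n}d\log a_{1i_{\pi(1)}}\wedge\dots\wedge d\log a_{ni_{\pi(n)}} .$$
These forms are linearly independent for distinct monomials. So $\Phi$ is, up to sign, the $n$-th elementary symmetric polynomial. After correcting the sign of the cocycle, it represents $c_n^{\mathcal D}$. This proves Theorem 1.1a).

**Step 5. Generic frames.** Let $E$ be a bundle on a compact manifold $X$ of real dimension $r$. Choose finitely many local frames $e_\alpha$ whose domains cover $X$. The values of their transition functions at any point generate a field of transcendence degree at most a fixed number $\tau$.

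Choose matrices $g_j\in G(\mathbb C)$ with algebraically independent entries, arranged in $r+1$ groups of $(r+1)\tau+1$ matrices each. At a point $x$, we can discard at most $\tau$ of the $g_j$ so that the rest are algebraically independent over the values of the transition functions. Then any frames $e_{\alpha_0}g_{j_0},\dots,e_{\alpha_p}g_{j_p}$ with distinct remaining indices $j_i$ give a point of $B_p$. After shrinking the domains of the $e_\alpha$ to compact subsets whose interiors still cover $X$, this holds on a neighbourhood of $x$.

Refine these neighbourhoods to a finite closed cover $\{Z_\lambda\}$ of multiplicity at most $r+1$. Each $Z_\lambda$ comes with at most $\tau$ discarded indices.

Let $U_i$ be the open stars of the vertices in the barycentric subdivision of a fine triangulation. Each $U_i$ lies in the domain of some $e_\alpha$, and meets at most $r+1$ of the $Z_\lambda$. The stars have $r+1$ colours, and stars of the same colour are disjoint.

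On $U_i$ take a frame $e_\alpha g_j$, where $g_j$ belongs to the group of its colour and is not discarded on any $Z_\lambda$ meeting $U_i$. The size of the groups makes this possible. Every point of $U_{i_0}\cap\dots\cap U_{i_p}$ lies in some $Z_\lambda$, so the transition functions take values in $B_p$. They are holomorphic if the $e_\alpha$ are. Pulling back $(C_p)$, or just its exponential component in the topological case, gives the required cocycle. Theorem 1.1 is proved. ∎

**Remark.** The intersections of the $U_i$ are contractible, so branches of all the functions can be chosen on them. The exponential complex formed from any $\mathbb Q$-space of functions containing $2\pi i$ is a resolution of $\mathbb Q(n)$. So, as in the treatment of $c_2$ in [G15], a diagram chase turns our cocycle into one with values in $\mathbb Q(n)$. No further integration is needed.
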